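\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\psd}[1]{\mathbb{S}^{#1}_+}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tp}{^{\mathsf{T}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pcut}{P_{T\text{-cut}}^{\uparrow}}
\newcommand{\Pjoin}{P_{T\text{-join}}^{\uparrow}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rkpsd}{rk_{psd}}

\title{Semidefinite Relaxations of Arbitrary Gap\\ for Odd Cuts and Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Minimum odd cuts can be computed in polynomial time, yet Walter \& Weltge showed that even the radial cones of the odd-cut polyhedron require linear extended formulations of exponential size.
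One may hope for small formulations if semidefinite constraints and a large approximation factor are allowed.

We rule this out.
Every semidefinite relaxation that approximates the odd-cut polyhedron of $K_n$ within some finite factor has size $2^{\Omega(n)}$, even if the guarantee is required at only one vertex.
The bound does not depend on the factor.
It also holds for semidefinite programs that merely decide whether a graph has a perfect matching.
As a consequence, monotone circuits for perfect matching in general graphs have size $2^{\Omega(n)}$, which is optimal and improves on the bound $2^{n^{1/3-o(1)}}$ of Cavalar et al.

The proof uses an exact restriction theorem for semidefinite factorizations twice: first to reduce the matching problem to a pattern matrix, and then to pass from that matrix to sums of squares.
\end{abstract}

{\small\textbf{Keywords ---} semidefinite extension; radial cone; odd-cut polyhedron; perfect matching; monotone complexity}

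\section{Introduction}

A \emph{semidefinite extension} of a convex set $Q$ is a representation $Q=\pi(\mathcal{L}\cap\psd{r})$, where $\psd{r}$ is the cone of positive semidefinite $r\times r$ matrices, $\mathcal{L}$ is an affine subspace, and $\pi$ is an affine map.
Its \emph{size} is $r$.
Restricting to diagonal matrices gives the linear extensions studied by Yannakakis~\cite{Yannakakis}.
A basic question is how much of efficient combinatorial optimization can be expressed by small extensions.

The standard test cases are perfect matchings and odd cuts of the complete graph $K_n=(V_n,E_n)$, with $n$ even.
Both can be optimized in polynomial time, the latter for nonnegative weights~\cite{Edmonds,PadbergRao}.
Rothvo\ss{}~\cite{Rothvoss} proved that linear extensions of the perfect-matching polytope have size $2^{\Omega(n)}$.
Its \emph{radial cones}, which retain only the inequalities that are tight at a given vertex, have linear extensions of size $O(n^3)$ by a result of Ventura \& Eisenbrand~\cite{VenturaEisenbrand}.
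Walter \& Weltge~\cite{WalterWeltge} showed that for the odd-cut polyhedron the radial cones are exponentially hard as well.

Besides working locally, one can ask for less by accepting an approximation.
Relaxations with approximation factor $1/\eps$ correspond to factorizations of the matrix
\[
  S_n(\eps)_{U,M} := |M\cap\delta(U)|-\eps ,
\]
whose rows are the sets $U\subseteq V_n$ of odd size and whose columns are the perfect matchings $M$ of $K_n$.
Braun \& Pokutta~\cite{BraunPokutta} proved that its nonnegative rank is exponential for each fixed $\eps>0$, and Part~\cite{Part} extracted superpolynomial bounds down to $\eps$ of order $\log\log n/\log n$.
A recent preprint of OpenAI~\cite{OpenAI} shows that its positive semidefinite rank is exponential for each fixed $\eps>0$, once $n$ exceeds a threshold that depends on $\eps$.

These proofs control an error term that must be small compared to $\eps$.
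Bounds that hold for \emph{all} $\eps>0$ are of a different nature, because $S_n(0)$ has nonnegative rank at most $\binom{n}{2}$.
A relaxation with an arbitrary finite factor only has to distinguish optimal value zero from positive optimal value.
Already in the linear case this model simulates monotone circuits and real monotone span programs, and lower bounds for it were asked for by de Oliveira Oliveira \& Pudl\'ak~\cite{OliveiraPudlak} and Hrube\v{s}~\cite{Hrubes}; see also~\cite{Part}.
For monotone circuits computing perfect matching, Razborov's bound $n^{\Omega(\log n)}$~\cite{Razborov} was improved only in 2025, when Cavalar, G\"o\"os, Riazanov, Sofronova \& Sokolov~\cite{Cavalar} obtained $2^{n^{1/3-o(1)}}$.

\paragraph{Our results.}
\begin{enumerate}[leftmargin=1.5em]
\item We show that locality, semidefinite constraints and an arbitrary approximation factor, taken together, do not yield a subexponential formulation for odd cuts.
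We write $K_P(v)$ for the radial cone of $P$ at $v$.
\begin{theorem}\label{ThmIntro}
There are constants $c>0$ and $n_0$ with the following property.
Let $n\ge n_0$ be even, let $v$ be a vertex of the odd-cut polyhedron $P$ of $K_n$, and let $\eps\in(0,1]$ be arbitrary.
Then every semidefinite extension of a set $Q$ with $P\subseteq Q\subseteq\eps\cdot K_P(v)$ has size at least $2^{cn}$.
\end{theorem}
This covers all finite-factor relaxations of $P$ and of $K_P(v)$.
No assumption is made on the coefficients of the extension.

\item Behind Theorem~\ref{ThmIntro} is a bound on the positive semidefinite rank that is uniform in the shift.
\begin{theorem}\label{ThmMatrix}
There are constants $c>0$ and $n_0$ such that $\rkpsd S_n(\eps)\ge 2^{cn}$ for all even $n\ge n_0$ and all $\eps\in(0,1]$.
\end{theorem}

\item We deduce that semidefinite programs of subexponential size cannot even decide the existence of a perfect matching (Corollary~\ref{CorDecide}).
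In particular, monotone circuits and real monotone span programs for perfect matching have size $2^{\Omega(n)}$ (Corollary~\ref{CorMonotone}).
Dynamic programming over node subsets gives monotone circuits of size $O(n2^n)$, so their complexity is $2^{\Theta(n)}$.
Unlike~\cite{Razborov,Cavalar}, we need non-bipartite graphs, as must any argument that also applies to linear programs.
\end{enumerate}

\paragraph{Outline.}
Section~\ref{SecOverview} fixes notation, states the restriction theorem and explains how it is used.
That theorem is proved in Section~\ref{SecRestriction}.
Section~\ref{SecMain} contains the reduction from matchings to pattern matrices and the proofs of the results above.
The appendix recalls Grigoriev's lower bound for parity constraints.

\section{Overview}\label{SecOverview}

We write $\langle A,B\rangle=\tr(A\tp B)$, and $\|\cdot\|_F$ and $\|\cdot\|$ for the Frobenius and operator norms.
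Finite sets carry the uniform distribution.
The \emph{positive semidefinite rank} $\rkpsd S$ of a nonnegative matrix $S$ is the least $r$ such that $S_{ij}=\langle A_i,B_j\rangle$ for some $A_i,B_j\in\psd{r}$.
Its connection to extensions is standard~\cite{GPT}, and we need it in the following form.

\begin{proposition}\label{PropFactor}
Suppose that $Q$ has a semidefinite extension of size $r$.
For finitely many points $p_i\in Q$ and affine functions $g_j$ that are nonnegative on $Q$, the matrix $(g_j(p_i))_{i,j}$ has positive semidefinite rank at most $r+1$.
\end{proposition}
\begin{proof}
Let $Q=\pi(\mathcal{L}\cap\psd{r})$.
After passing to the smallest face of $\psd{r}$ that contains $\mathcal{L}\cap\psd{r}$, we may assume that $\mathcal{L}$ contains a positive definite matrix.
Strong duality then yields $B_j\succeq0$ and $\beta_j\ge0$ with $g_j(\pi(X))=\langle X,B_j\rangle+\beta_j$ for all $X\in\mathcal{L}$.
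Evaluate this at feasible preimages of the points $p_i$.
\end{proof}

\paragraph{$T$-joins, $T$-cuts and radial cones.}
Let $T\subseteq V_n$ have even size.
A \emph{$T$-join} is an edge set whose odd-degree nodes are exactly those in $T$.
A \emph{$T$-cut} is a cut $\delta(U)$ with $|U\cap T|$ odd.
Adding $\R_+^{E_n}$ to the convex hulls of their characteristic vectors gives the polyhedra $\Pjoin$ and $\Pcut$.
For $T=V_n$, the latter is the \emph{odd-cut polyhedron}.
Every $T$-join $J$ meets every $T$-cut $C$, so $x(J)\ge1$ is valid for $\Pcut$ and $x(C)\ge1$ is valid for $\Pjoin$.
As in~\cite{WalterWeltge}, the radial cone $K_P(v)$ is the set of points that satisfy all inequalities valid for $P$ and tight at $v$.

\paragraph{Restrictions and sums of squares.}
For $z\in\{\pm1\}^N$ and $S\subseteq[N]$, let $\chi_S(z)=\prod_{i\in S}z_i$.
Degrees refer to expansions in these monomials.
A matrix-valued function $\Gamma$ on $\{\pm1\}^N$ is a \emph{sum of squares of degree $d$} if $\Gamma=G\tp G$ for a rectangular matrix $G$ whose entries have degree at most $d$.
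Such functions are closed under addition.

Let $Y_{m,N}:=(\{\pm1\}^m)^N$.
A \emph{pointer} $x\in[m]^N$ selects one coordinate from each of the $N$ blocks of $y\in Y_{m,N}$, which gives $y_x:=(y_{1,x_1},\dots,y_{N,x_N})$.
For a matrix-valued function $B$ on $Y_{m,N}$, we call $\Gamma$ an \emph{$x$-restriction} of $B$ if, for every $z\in\{\pm1\}^N$, the matrix $\Gamma(z)$ is an affine combination of the matrices $B(y)$ with $y_x=z$.

\begin{theorem}\label{ThmRestriction}
For every $\gamma\in(0,1)$ there are integers $m=m(\gamma)\ge2$ and $N_0$ such that the following holds for all $N\ge N_0$, $r\le2^N$ and $B:Y_{m,N}\to\psd{r}$.
For all but a $2^{-N}$ fraction of the pointers $x$, the function $B$ has an $x$-restriction that is a sum of squares of degree $\gamma N$.
\end{theorem}

The \emph{pattern matrix}~\cite{Sherstov} of $f:\{\pm1\}^N\to\R_+$ has the entries $f(y_x)$, for $y\in Y_{m,N}$ and $x\in[m]^N$.
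Lee, Raghavendra \& Steurer~\cite{LRS} related the positive semidefinite rank of such matrices to approximations of $f$ by sums of squares; see Kothari \& Lin~\cite{KothariLin} for recent exponential bounds.
Theorem~\ref{ThmRestriction} gives a version without error term.

\begin{corollary}\label{CorPattern}
Let $m=m(\gamma)$ and $N\ge N_0$.
If the pattern matrix of $f$ has positive semidefinite rank at most $2^N$, then $f$ is a sum of squares of degree $\gamma N$.
\end{corollary}
\begin{proof}
Write $f(y_x)=\langle B(y),K_x\rangle$, and let $G\tp G$ be an $x$-restriction of $B$ as in Theorem~\ref{ThmRestriction}.
Then $f(z)=\langle G(z)\tp G(z),K_x\rangle=\|G(z)K_x^{1/2}\|_F^2$.
\end{proof}

\paragraph{From matchings to pattern matrices.}
Corollary~\ref{CorPattern} does not apply directly to $S_n(\eps)$.
A pointer ignores most coordinates of $y$, whereas a perfect matching has to cover every node.
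To emulate a pointer, a matching must pair up the unused nodes without crossing the cut, and so it has to depend on the cut.
Our reduction removes this dependence.
We hide the places where the pairing matters among many places where it does not, and we apply Theorem~\ref{ThmRestriction} to the factors of the \emph{matchings}.
The resulting factors depend on the relevant pairings only through polynomials of small degree.
Their monomials can be moved into the factor of the cut, at an affordable increase in size.
What remains is a factorization of a pattern matrix.

\section{Restrictions of matrix-valued functions}\label{SecRestriction}

We prove Theorem~\ref{ThmRestriction} in two stages.
The first finds a restriction that agrees with a sum of squares up to a multiplicative factor.
It yields coordinates in which small additive errors are harmless.
The second stage restricts further and absorbs these errors.

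\paragraph{Approximation up to a factor.}
We begin with a rescaling lemma in the spirit of Forster~\cite{Forster}.

\begin{lemma}\label{LemCap}
Let $\Omega$ be a finite set, $A:\Omega\to\psd{D}$ and $K>D$.
There is a function $\rho:\Omega\to[0,1]$ with $\Pr[\rho<1]\le D/K$ and $\rho(y)A(y)\preceq K\,\E[\rho A]$ for all $y\in\Omega$.
\end{lemma}
\begin{proof}
Both conditions are preserved under limits, so we may replace $A$ by $A+\eta I$ and assume that all $A(y)$ are positive definite.
For $t:\Omega\to\R_+$, put
\[
  \Phi(t):=\ln\det\E[e^{-t}A]+K\,\E[t].
\]
Up to an additive constant, $\Phi(t)$ is at least $-D\min t+K\,\E[t]\ge(K-D)\,\E[t]$.
Hence $\Phi$ has a minimizer $t$.
Let $\rho:=e^{-t}$ and $\Sigma:=\E[\rho A]$.
Optimality gives $\rho(y)\tr(\Sigma^{-1}A(y))\le K$, with equality if $\rho(y)<1$.
Thus $\rho(y)A(y)\preceq K\Sigma$ and $K\Pr[\rho<1]\le\E[\rho\tr(\Sigma^{-1}A)]=D$.
\end{proof}

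\begin{lemma}\label{LemEntropy}
Let $A:\{\pm1\}^L\to\psd{D}$ satisfy $\E[A]=I$ and $A(y)\preceq KI$ for all $y$.
Then the matrices $C_j:=\E[y_jA]$ satisfy $\sum_j\|C_j\|_F^2\le2D\ln K$.
\end{lemma}
\begin{proof}
Consider the density matrix $\bigoplus_y2^{-L}A(y)/D$ on classical registers $Y=(Y_1,\dots,Y_L)$ and a $D$-dimensional register $Q$.
Let $\mathsf S$ denote von Neumann entropy.
We have $\mathsf S(Q)=\ln D$, and all eigenvalues of the joint state are at most $2^{-L}K/D$.
Hence $\mathsf S(Y\mid Q)\ge L\ln2-\ln K$.

The state of $Y_jQ$ consists of the two blocks $(I\pm C_j)/(2D)$.
Since $(1+s)\ln(1+s)+(1-s)\ln(1-s)\ge s^2$ on $[-1,1]$, we get $\mathsf S(Y_j\mid Q)\le\ln2-\|C_j\|_F^2/(2D)$.
The claim follows from $\mathsf S(Y\mid Q)\le\sum_j\mathsf S(Y_j\mid Q)$, which is a consequence of strong subadditivity~\cite{LiebRuskai}.
\end{proof}

The next lemma says that no direction of $A$ is almost entirely supported on a random subcube.
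It is important that the threshold $\theta_N$ is close to $2^{-N}$.

\begin{lemma}\label{LemLeak}
Let $A$ be as in Lemma~\ref{LemEntropy}, let $L\ge2N$ and $0<\tau\le1/4$, and put
\[
  \theta_i:=\frac{\tau^2}{8}\Big(\frac{(1-3\tau)^2}{2}\Big)^i .
\]
Let $Z\subseteq\{\pm1\}^L$ be obtained by fixing $N$ random distinct coordinates to random signs.
Then $I-\E[\one_ZA]\succeq\theta_NI$, except with probability at most $D\big(4\ln(2K)/(\tau^2L)\big)^N$.
\end{lemma}
\begin{proof}
Fix the coordinates one at a time.
Let $Z_i$ be the subcube after $i$ steps and $A_i:=\E[\one_{Z_i}A]$.
Let $E_i$ be the span of the eigenvectors of $I-A_i$ with eigenvalue less than $\theta_i$.
Since $\dim E_0=D$, it suffices to prove
\begin{equation}\label{EqShrink}
  \E[\dim E_{i+1}\mid Z_i]\le\frac{4\ln(2K)}{\tau^2L}\dim E_i .
\end{equation}
Suppose that the next step imposes $y_j=s$.
Put $\Delta:=\E[\one_{Z_i}sy_jA]$ and $R:=A_i-A_{i+1}=(A_i-\Delta)/2$.
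Then $\|\Delta\|\le1$ and $0\preceq R\preceq I$.

Compress $A$ to $E_i$.
The average of the compression over $Z_i$ is $2^iA_i|_{E_i}\succeq I/2$.
After normalizing this average to the identity, Lemma~\ref{LemEntropy} applies on $Z_i$ with the bound $2K$.
Each resulting matrix $C_j$ has at most $\|C_j\|_F^2/\tau^2$ eigenvalues of absolute value greater than $\tau$, and there are at least $L/2$ choices for $j$.
Hence $E_i$ has a subspace $E'$ on which $\Delta\preceq\tau A_i$ and whose expected codimension in $E_i$ is at most the right-hand side of~\eqref{EqShrink}.

By the min-max principle, it remains to show that $h\tp(I-A_{i+1})h\ge\theta_{i+1}|h|^2$ whenever $h=e+g$ with $e\in E'$ and $g\perp E_i$.
We use $I-A_{i+1}=(I-A_i)+R$, where both summands are positive semidefinite.
If $|g|\ge(1-3\tau)|e|$, then
\[
  h\tp(I-A_i)h\ge\theta_i|g|^2\ge\theta_{i+1}|h|^2 .
\]
Otherwise, we have $e\tp Re\ge(1-\tau)(1-\theta_i)|e|^2/2\ge(1-2\tau)|e|^2/2$.
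Since $e\tp A_ig=0$, we also have $e\tp Rg=-e\tp\Delta g/2\ge-|e||g|/2$.
Thus $e\tp Rh\ge\tau|e|^2/2$, and Cauchy--Schwarz gives
\[
  h\tp Rh\ge\frac{(e\tp Rh)^2}{e\tp Re}\ge\frac{\tau^2}{4}|e|^2\ge\frac{\tau^2}{8}|h|^2\ge\theta_{i+1}|h|^2 .\qedhere
\]
\end{proof}

We apply this to a space that does not depend on the pointer.
Multiplication by $\chi_{[N]}$ turns high degree into low degree, which keeps that space small.
A similar degree gap drives the rank method for monotone span programs~\cite{PitassiRobere}.
Let $\binom{N}{\le k}$ denote the number of subsets of $[N]$ of size at most $k$.

\begin{proposition}\label{PropMult}
For every $\delta\in(0,1)$ there is an $m\ge2$ such that the following holds for all sufficiently large $N$, all $r\le2^N$ and all $B:Y_{m,N}\to\psd{r}$.
For all but a $4^{-N}$ fraction of the pointers $x$, there are an $x$-restriction $F$ of $B$, a $D\times r$ matrix $G$ of degree at most $\delta N$ with $D\le r\binom{N}{\le\delta N}$, and a function $t\ge0$ with $\E[t]=D$, such that
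\[
  F(w)\preceq2^{\delta N}G(w)\tp G(w)
  \quad\text{and}\quad
  G(w)\tp G(w)\preceq t(w)F(w)
  \qquad\text{for all }w\in\{\pm1\}^N .
\]
\end{proposition}
\begin{proof}
Choose $\tau\in(0,1/4]$ with $(1-3\tau)^{-2}\le2^{\delta/2}$, and let $k:=\lfloor\delta N\rfloor$.
Let $\mathcal{W}$ be the span of the $\R^r$-valued functions $y\mapsto\chi(y)B(y)^{1/2}f$, where $f\in\R^r$ and $\chi$ is a monomial of degree less than $N-k$ in the $mN$ variables.
There are at most $m^s(1+1/m)^{mN}\le e^Nm^s$ monomials of degree at most $s$.
Therefore $\dim\mathcal{W}\le(2e)^Nm^{(1-\delta)N}$.

Apply Lemma~\ref{LemCap} with $K:=2^{N+1}(2em)^N$ to the pointwise Gram matrices of a basis of $\mathcal{W}$.
We obtain $\rho$ with $\Pr[\rho<1]\le2^{-N-1}$ and $\rho(y)|h(y)|^2\le K\,\E[\rho|h|^2]$ for all $h\in\mathcal{W}$ and all $y$.
Take an orthonormal basis for the form $\E[\rho|h|^2]$ on $\mathcal{W}$ modulo its kernel.
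Its pointwise Gram matrices, multiplied by $\rho$, satisfy the hypotheses of Lemma~\ref{LemLeak}, with $L=mN$ and $\ln(2K)\le N\ln(50m)$.

The random subcube of that lemma has the form $\{y:y_x=w\}$ with probability $m^N/\binom{mN}{N}\ge e^{-N}$, and given this event, $(x,w)$ is uniform.
Taking a union bound over $w$, we find that all but a fraction $\big(16e^2\ln(50m)/(\tau^2m^\delta)\big)^N$ of the pointers $x$ satisfy
\begin{equation}\label{EqLeak}
  \E\big[\one_{\{y_x\ne w\}}\,\rho|h|^2\big]\ge\theta_N\,\E\big[\rho|h|^2\big]
  \qquad\text{for all }h\in\mathcal{W}\text{ and all }w .
\end{equation}
For large enough $m$, the exceptional fraction is at most $4^{-N}$.

Fix $x$ satisfying~\eqref{EqLeak}.
Let $F_0(w):=\E[\rho B\mid y_x=w]$ and $F(w):=F_0(w)/\E[\rho\mid y_x=w]$.
The denominator lies in $[1/2,1]$, so $F$ is an $x$-restriction of $B$ with $F_0\preceq F\preceq2F_0$.
Write $|f|_w^2:=f\tp F_0(w)f$.
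Call $g:\{\pm1\}^N\to\R^r$ \emph{high} if all its monomials have degree greater than $k$.
For such $g$, the function $y\mapsto\chi_{[N]}(y_x)B(y)^{1/2}g(y_x)$ lies in $\mathcal{W}$.
Thus~\eqref{EqLeak} implies
\begin{equation}\label{EqHigh}
  \sum_{w'\ne w}|g(w')|_{w'}^2\ge\theta_N|g(w)|_w^2\qquad\text{for all }w .
\end{equation}

Let $\mathcal{R}$ be the space of functions $\varphi:\{\pm1\}^N\to\R^r$ such that $\varphi(w)$ lies in the range of $F_0(w)$ for each $w$, with inner product $\E[\varphi\tp\varphi']$.
Let $\mathcal{H}:=\{F_0^{1/2}g:g\text{ high}\}\subseteq\mathcal{R}$, and let $\varphi_1,\dots,\varphi_D$ be an orthonormal basis of the orthogonal complement of $\mathcal{H}$ in $\mathcal{R}$.
The functions $F_0^{1/2}\varphi_a$ are linearly independent and orthogonal to all high functions.
Hence they have degree at most $k$, and $D\le r\binom{N}{\le k}$.
We take them as the rows of $G$ and put $t:=\sum_a|\varphi_a|^2$.
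Then $\E[t]=D$, and Cauchy--Schwarz gives $G\tp G\preceq tF_0\preceq tF$.

For the other inequality, fix $w$ and $f\in\R^r$, and let $\xi:=2^N\one_{\{w\}}F_0(w)^{1/2}f\in\mathcal{R}$.
The entries of $G(w)f$ are the inner products of $\xi$ with the $\varphi_a$.
So $|G(w)f|^2$ is the squared distance of $\xi$ from $\mathcal{H}$.
By~\eqref{EqHigh}, the squared distance of $\xi$ from any $F_0^{1/2}g\in\mathcal{H}$ is at least
\[
  2^{-N}\big(|2^Nf-g(w)|_w^2+\theta_N|g(w)|_w^2\big)\ge2^{N-1}\theta_N|f|_w^2 .
\]
Consequently $F\preceq32\tau^{-2}(1-3\tau)^{-2N}G\tp G\preceq2^{\delta N}G\tp G$ for large $N$.
\end{proof}

\paragraph{Approximation up to an additive error.}
The following lemma is a variant of the smoothing theorem in~\cite{OpenAI}, which also tracks the Frobenius norm of a weighted Gram matrix.
For bits there is a short proof, based on a special case of Ando's inequality for square roots~\cite{Ando}.

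\begin{lemma}\label{LemAdditive}
Let $\Lambda:Y_{m,N}\to\psd{D}$ and let $d\ge0$ be an integer.
There are sums of squares $\Sigma_x$ of degree $d$, one for each pointer $x$, such that
\[
  \E_x\max_z\big\|\E[\Lambda\mid y_x=z]-\Sigma_x(z)\big\|_F^2\le8^Nm^{-d/2}\,\E\|\Lambda\|_F^2 .
\]
\end{lemma}
\begin{proof}
Let $\lambda:=\sqrt m$.
For $i=0,\dots,N$ we construct a matrix $K_i\succeq0$ that depends on $x_1,\dots,x_i$ and on the blocks $y_{i+1},\dots,y_N$.
It consists of $D\times D$ submatrices $K_i[S,S']$ for $S,S'\subseteq[i]$, and satisfies $\E\|K_i\|_F^2\le2^i\,\E\|\Lambda\|_F^2$ and
\begin{equation}\label{EqGram}
  \E[\Lambda\mid y_{1,x_1}=z_1,\dots,y_{i,x_i}=z_i,\ y_{i+1},\dots,y_N]
  =\sum_{S,S'\subseteq[i]}\frac{\chi_S(z)\chi_{S'}(z)}{\lambda^{(|S|+|S'|)/2}}\,K_i[S,S'] .
\end{equation}
Start with $K_0:=\Lambda$.
Given $K_i$, fix all its arguments except $y_{i+1}$.
Averaging over $y_{i+1}$, put $\bar K:=\E[K_i]$ and $\Delta_j:=\E[y_{i+1,j}K_i]$.
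For $j=x_{i+1}$, the matrices $\bar K\pm\Delta_j$ are the averages of $K_i$ given $y_{i+1,j}=\pm1$.
Write their positive semidefinite square roots as $\alpha\pm\beta$, so that $\bar K=\alpha^2+\beta^2$ and $\Delta_j=\alpha\beta+\beta\alpha$.
Define
\[
  K_{i+1}:=\begin{pmatrix}\alpha&\sqrt\lambda\,\beta\end{pmatrix}\tp\begin{pmatrix}\alpha&\sqrt\lambda\,\beta\end{pmatrix},
\]
where the second half of the rows and columns corresponds to the sets containing $i+1$.
Then~\eqref{EqGram} holds for $i+1$, because $(\alpha+z_{i+1}\beta)^2=\bar K+z_{i+1}\Delta_j$.

In an eigenbasis of $\beta$, the diagonal entries of $\Delta_j$ are $2\alpha_{ll}\beta_{ll}$, and $\alpha_{ll}\ge|\beta_{ll}|$.
Hence $\|\beta^2\|_F\le\|\Delta_j\|_F/2$.
Together with $0\preceq\alpha^2\preceq\bar K$, this gives
\[
  \|K_{i+1}\|_F^2=\|\alpha^2+\lambda\beta^2\|_F^2\le2\|\bar K\|_F^2+\tfrac m2\|\Delta_j\|_F^2 .
\]
By Parseval's identity, the average of the right-hand side over $j\in[m]$ is at most $2\,\E\|K_i\|_F^2$.
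This completes the construction.

Let $\Sigma_x$ consist of the terms of~\eqref{EqGram} for $i=N$ with $|S|,|S'|\le d$.
It is a sum of squares of degree $d$.
The remaining terms have total Frobenius norm at most $\lambda^{-d/2}2^N\|K_N\|_F$.
\end{proof}

A small signed reweighting makes conditional expectations exactly of low degree.

\begin{lemma}\label{LemWeights}
Let $\mathcal{V}$ be a space of real functions on $Y_{m,N}$, let $d\ge0$ be an integer, and let $\eta\in(0,1]$.
For all but a fraction $2^{N+1}m^{-d}\eta^{-2}\dim\mathcal{V}$ of the pointers $x$, there is a function $\omega:Y_{m,N}\to\R$ with the following properties:
$\E[(\omega-1)^2]\le\eta^2$; $\E[\omega\mid y_x=z]=1$ for all $z$; and $z\mapsto\E[\omega u\mid y_x=z]$ has degree at most $d$ for all $u\in\mathcal{V}$.
\end{lemma}
\begin{proof}
We work in $L^2(Y_{m,N})$.
Let $\mathcal{H}_x$ be spanned by the functions $\chi_S(y_x)u(y)$ with $|S|>d$ and $u\in\mathcal{V}$, together with the functions $\chi_S(y_x)$ with $S\ne\emptyset$.
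Let $p_x$ be the orthogonal projection of the constant function $1$ onto $\mathcal{H}_x$.

Let $\mathcal{P}_s$ be the span of the monomials of degree less than $s$ that use at most one variable per block.
Let $\mathcal{U}$ be the span of all products of a function in $\mathcal{V}$ and one in $\mathcal{P}_{N-d}$, so that $\dim\mathcal{U}\le2^Nm^{N-d}\dim\mathcal{V}$.
Multiplication by $e_x:=\chi_{[N]}(y_x)$ is an isometry that sends $1$ to $e_x$ and $\mathcal{H}_x$ into $\mathcal{U}+\mathcal{P}_N$.
The $m^N$ functions $e_x$ are orthonormal and orthogonal to $\mathcal{P}_N$.
So Bessel's inequality yields $\sum_x\|p_x\|_2^2\le\dim\mathcal{U}$.

By Markov's inequality, $\|p_x\|_2^2\le\eta^2/2$ outside the stated fraction of pointers.
For such $x$, let $\omega:=(1-p_x)/(1-\|p_x\|_2^2)$.
It has mean $1$, is orthogonal to $\mathcal{H}_x$, and satisfies $\|\omega-1\|_2^2=\|p_x\|_2^2/(1-\|p_x\|_2^2)\le\eta^2$.
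\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmRestriction}]
Choose $m_2$ with $m_2^\gamma\ge2^{250}$, and put $d:=\lfloor\gamma N/4\rfloor$ and $N_1:=m_2N$.
For large $N$ we have $m_2^d\ge2^{60N}$.
Choose $\delta>0$, independently of $N$, so small that $\delta m_2\le\gamma/2$ and $\binom{N_1}{\le\delta N_1}\le2^N$.
Let $m_1$ be the constant of Proposition~\ref{PropMult} for $\delta$, and let $m:=m_1m_2$.

We identify $Y_{m,N}$ with $Y_{m_1,N_1}$, and $\{\pm1\}^{N_1}$ with $Y_{m_2,N}$.
Independent uniform pointers $x'\in[m_1]^{N_1}$ and $x\in[m_2]^N$ compose to a uniform pointer in $[m]^N$.
An $x$-restriction of an $x'$-restriction is a restriction for the composed pointer.

Except with probability $4^{-N_1}$ over $x'$, we obtain $F$, $G$ and $t$ as in Proposition~\ref{PropMult}, with $D\le2^{2N}$.
Fix such an $x'$.
Let $\kappa:=2^{-5N}$ and $\Omega:=\{w:t(w)>1/\kappa\}$, so that $\Pr[\Omega]\le2^{-3N}$.
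The matrix $F-\kappa(1-\one_\Omega)G\tp G$ lies between $0$ and $2^NG\tp G$.
Conjugating it with the pseudoinverse of $G$ shows that it equals $G\tp M_1G$ for some $M_1$ with $0\preceq M_1(w)\preceq2^NI$.
Thus
\[
  F=G\tp MG,\qquad\text{where }M:=M_1+\kappa(1-\one_\Omega)I .
\]
Let $v(w)$ be the vector of all monomials in $w$ of degree at most $\delta N_1$; it has at most $2^N$ entries.
The matrices $\Lambda:=vv\tp\otimes M$ and $\Lambda_1:=vv\tp\otimes M_1$ have size at most $2^{3N}$ and Frobenius norm at most $2^{3N+1}$.
They do not depend on $x$.

Apply Lemma~\ref{LemAdditive} to $\Lambda_1$.
Except with probability $2^{-7N+2}$ over $x$, the function $\E[\Lambda_1\mid w_x=z]$ is within $2^{-7N}$ of a sum of squares $\Sigma$ of degree $d$, for every $z$.
Apply Lemma~\ref{LemWeights} to the span of the entries of $\Lambda$, with $\eta:=2^{-11N}$.
Except with probability $2^{-31N+1}$, we obtain a function $\omega$ as in that lemma.
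The three failure probabilities sum to less than $2^{-N}$, and we fix $x$ for which nothing fails.

Let $\tilde v$ consist of those monomials in $v$ that involve no coordinate selected by $x$, and mark the corresponding principal submatrices with a tilde.
Note that $\E[\tilde v\tilde v\tp\mid w_x=z]=I$.
Define $\Gamma$ and $\Xi$ by
\[
  \Gamma(z):=\E[\omega\tilde\Lambda\mid w_x=z]=\tilde\Sigma(z)+\kappa I+\Xi(z).
\]
Then $\Xi$ is the sum of the three terms
\[
  \E[\tilde\Lambda_1\mid w_x=z]-\tilde\Sigma(z),\qquad
  -\kappa\,\E[\one_\Omega\,\tilde v\tilde v\tp\otimes I\mid w_x=z],\qquad
  \E[(\omega-1)\tilde\Lambda\mid w_x=z].
\]
Averaged over $z$, their operator norms are at most $2^{-7N}$, $\kappa2^N\Pr[\Omega]$ and $\eta2^{3N+1}$, respectively.
Each of these is at most $2^{-7N}$.
Writing $\Xi=\sum_S\chi_S\Xi_S$, we get $\sum_S\|\Xi_S\|\le3\cdot2^{-6N}\le\kappa$.

Since $\Gamma$ has degree at most $d$ and $\tilde\Sigma$ has degree at most $2d$, only sets $S$ with $|S|\le2d$ occur in $\Xi$.
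The identity
\[
  \|\Xi_S\|I+\chi_S\Xi_S=\Big(\frac{1+\chi_S}{2}\Big)^2\big(\|\Xi_S\|I+\Xi_S\big)+\Big(\frac{1-\chi_S}{2}\Big)^2\big(\|\Xi_S\|I-\Xi_S\big)
\]
therefore shows that $\kappa I+\Xi$, and hence $\Gamma$, is a sum of squares of degree $2d$.

Finally, expand $G$ in the unselected coordinates as $G(w)=(\tilde v(w)\otimes I)\tp H(w_x)$, where $H$ has degree at most $\delta N_1\le\gamma N/2$.
Then $F(w)=H(w_x)\tp\tilde\Lambda(w)H(w_x)$, and so
\[
  \E[\omega F\mid w_x=z]=H(z)\tp\Gamma(z)H(z).
\]
The left-hand side is an $x$-restriction of $F$.
The right-hand side is a sum of squares of degree $\gamma N/2+2d\le\gamma N$.
\end{proof}

\section{Relaxations of $T$-join and $T$-cut polyhedra}\label{SecMain}

Our obstruction is an inconsistent system of parity constraints on an expander.
Such a system is also realized by cuts and matchings in~\cite{OpenAI}, with a different gadget.

There is a constant $h\in(0,1)$ such that, for all large even $t$, some cubic graph $H$ on a set $W$ of $t$ nodes satisfies $|\delta_H(X)|\ge h|X|$ whenever $|X|\le t/2$~\cite{Bollobas}.
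Identify its edge set with $[N]$, where $N=3t/2$.
Fix signs $b_u\in\{\pm1\}$ for $u\in W$ with product $-1$, and let
\[
  f(z):=\big|\{u\in W:\chi_{\delta_H(u)}(z)\ne b_u\}\big|\qquad\text{for }z\in\{\pm1\}^N .
\]
The following statement is due to Grigoriev; Appendix~\ref{SecAppendix} recalls the proof.

\begin{proposition}[\cite{Grigoriev}]\label{PropGrigoriev}
Let $t\ge6$ and $\gamma_0:=h/18$.
There is no $\eps>0$ for which $f-\eps$ is a sum of squares of degree $\gamma_0N$.
\end{proposition}

Put $p:=m(\gamma_0)$.
The next proposition is the reduction announced in Section~\ref{SecOverview}.

\begin{proposition}\label{PropReduction}
There is a constant $C$ such that the following holds for all large even $t$, all even $n\ge Ct$ and all $\eps\in(0,1]$.
If $r:=\rkpsd S_n(\eps)\le2^t$, then the pattern matrix of $f-\eps$ on $Y_{p,N}\times[p]^N$ has positive semidefinite rank at most $2^tr$.
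\end{proposition}
\begin{proof}
Choose $\gamma\in(0,1/2)$ such that $\binom{2p^3t}{\le2\gamma p^3t}\le2^t$ for all $t$.
Let $q:=m(\gamma)$ and $C:=1+4p^3q^2$.
Write $S_n(\eps)_{U,M}=\langle A_U,B_M\rangle$ with $A_U,B_M\in\psd{r}$.

\emph{The nodes.}
A \emph{slot} is a pair $s=(u,\lambda)$ with $u\in W$ and $\lambda\in[p]^{\delta_H(u)}$.
Each slot consists of $q^2$ \emph{cells}, indexed by $[q]^2$.
Each cell of the slot $(u,\lambda)$ consists of four nodes of $K_n$, labelled by the three edges in $\delta_H(u)$ and by the symbol $*$.
In addition, there is a node $c_u$ for every $u\in W$.
This uses $Ct$ nodes.
The remaining ones are paired by a fixed matching, which belongs to all matchings below, and they lie in none of the odd sets below.

For each slot, fix a surjection $\mu$ from $\{\pm1\}^2$ onto the three perfect matchings of its four labels.
Let $\mathcal I$ be the set of pairs $(s,i)$, where $s$ is a slot and $i\in\{1,2\}$; thus $|\mathcal I|=2p^3t$.
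A \emph{selection} $\sigma\in[q]^{\mathcal I}$ selects the cell $(\sigma_{s,1},\sigma_{s,2})$ in each slot $s$.

\emph{The odd sets.}
For a selection $\sigma$ and $y\in Y_{p,N}$, we define $U=U(y,\sigma)$ as follows.
It contains $c_u$ if and only if $b_u=-1$.
In the selected cell of the slot $(u,\lambda)$, it contains the node labelled $e$ if and only if $y_{e,\lambda_e}=-1$, and the node labelled $*$ if and only if $\prod_{e\in\delta_H(u)}y_{e,\lambda_e}=-1$.
It contains no other nodes.
Every cell meets $U$ in an even number of nodes, so $|U|$ is odd.

An even subset of four nodes is a union of edges of one of their perfect matchings.
Hence there is a vector $w(y)\in\{\pm1\}^{\mathcal I}$ such that, for each slot $s$, the matching $\mu(w(y)_{s,1},w(y)_{s,2})$ of the selected cell has no edge in $\delta(U)$.

\emph{The matchings.}
For a pointer $x\in[p]^N$, we call the $t$ slots $(u,x|_{\delta_H(u)})$ \emph{active}.
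Let $\mathcal I_x\subseteq\mathcal I$ consist of the pairs $(s,i)$ with $s$ inactive.
For $a\in(\{\pm1\}^q)^{\mathcal I_x}$, we define a perfect matching $M(x,\sigma,a)$ by three rules.
\begin{enumerate}[label=(\roman*)]
\item In an inactive slot $s$, each cell $(j,j')$ is matched internally by $\mu(a_{(s,1),j},a_{(s,2),j'})$.
\item In an active slot, each unselected cell is matched internally by $\mu(1,1)$.
\item In the selected cell of the active slot at $u$, the node labelled $*$ is matched to $c_u$.
The node labelled $e=\{u,u'\}$ is matched to the node labelled $e$ in the selected cell of the active slot at $u'$.
\end{enumerate}
Observe that $M(x,\sigma,a)$ depends on $\sigma$ only through the active slots.
The rest of $\sigma$ acts as a pointer into $a$, and we write $a_\sigma\in\{\pm1\}^{\mathcal I_x}$ for the entries that it selects.

We claim that
\begin{equation}\label{EqCrossing}
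  |M(x,\sigma,a)\cap\delta(U(y,\sigma))|=f(y_x)
  \qquad\text{whenever }a_\sigma=w(y)|_{\mathcal I_x} .
\end{equation}
Indeed, unselected cells are matched internally and are disjoint from $U$.
Selected cells of inactive slots contribute nothing, by the choice of $w(y)$.
In~(iii), the two nodes labelled $e$ both lie in $U$ if $y_{e,x_e}=-1$, and both lie outside $U$ otherwise.
Finally, the edge at $c_u$ lies in $\delta(U)$ exactly if $\chi_{\delta_H(u)}(y_x)\ne b_u$.

\emph{Choosing the selection.}
Pick $\sigma$ uniformly at random.
Fix $x$ and condition on the part of $\sigma$ in the active slots.
Then $a\mapsto B_{M(x,\sigma,a)}$ is a fixed function on $Y_{q,|\mathcal I_x|}$, and $\sigma|_{\mathcal I_x}$ is a uniform pointer.
We have $r\le2^t\le2^{|\mathcal I_x|}$, so Theorem~\ref{ThmRestriction} applies.
Except with probability $2^{-|\mathcal I_x|}=4^{-(p^3-1)t}$, it yields a $\sigma|_{\mathcal I_x}$-restriction $\Gamma_x$ of this function that is a sum of squares of degree $\gamma|\mathcal I|$.
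There are $p^{3t/2}<4^{(p^3-1)t}$ pointers $x$.
We can therefore fix a single $\sigma$ for which $\Gamma_x$ exists for every $x$.

Regard each $\Gamma_x$ as a function on $\{\pm1\}^{\mathcal I}$.
The matrix $\Gamma_x(w(y))$ is an affine combination of factors of matchings that satisfy~\eqref{EqCrossing}.
Hence
\begin{equation}\label{EqAlmost}
  \langle A_{U(y,\sigma)},\Gamma_x(w(y))\rangle=f(y_x)-\eps\qquad\text{for all }x\text{ and }y .
\end{equation}

\emph{Moving the monomials.}
Let $v(w)$ be the vector of all monomials on $\{\pm1\}^{\mathcal I}$ of degree at most $\gamma|\mathcal I|$.
It has at most $2^t$ entries.
As $\Gamma_x$ is a sum of squares of this degree, there is a matrix $K_x\succeq0$ of size at most $2^tr$ with $\Gamma_x(w)=(v(w)\otimes I)\tp K_x(v(w)\otimes I)$.
Now~\eqref{EqAlmost} reads
\[
  f(y_x)-\eps=\big\langle v(w(y))v(w(y))\tp\otimes A_{U(y,\sigma)},\ K_x\big\rangle .
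\]
The first matrix is positive semidefinite and depends only on $y$, while the second depends only on $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMatrix}]
Let $t$ be the largest even integer with $Ct\le n$, and suppose that $\rkpsd S_n(\eps)\le2^{t/2}$.
By Proposition~\ref{PropReduction}, the pattern matrix of $f-\eps$ has positive semidefinite rank at most $2^{3t/2}=2^N$.
By Corollary~\ref{CorPattern}, $f-\eps$ is then a sum of squares of degree $\gamma_0N$, contradicting Proposition~\ref{PropGrigoriev}.
None of the constants or thresholds involved depends on $\eps$.
\end{proof}

We turn to the polyhedral consequences, for arbitrary terminal sets $T$.
Both polyhedra below have exact linear extensions of size $O(n^22^{|T|})$~\cite{WalterWeltge}.
So the dependence on $|T|$ is optimal up to the constant in the exponent.

\begin{theorem}\label{ThmPolyhedra}
There is a constant $c>0$ such that the following holds whenever $|T|$ is even and sufficiently large.
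Let $\eps\in(0,1]$, and let $Q$ satisfy one of the conditions
\begin{enumerate}[label=(\roman*)]
\item $\Pjoin\subseteq Q\subseteq\eps\cdot\Pjoin$, or
\item $P\subseteq Q\subseteq\eps\cdot K_P(v)$, where $P=\Pcut$ and $v$ is a vertex of $P$.
\end{enumerate}
Then every semidefinite extension of $Q$ has size at least $2^{c|T|}$.
\end{theorem}
\begin{proof}
In case~(i), $Q$ contains the characteristic vectors of all perfect matchings of $T$, and it satisfies $x(\delta(U))\ge\eps$ for all odd $U\subseteq T$.
The matrix of slacks is $S_{|T|}(\eps)$ up to transposition, so Proposition~\ref{PropFactor} and Theorem~\ref{ThmMatrix} apply.

In case~(ii), $v$ is the characteristic vector of a $T$-cut $\delta(X)$, and we may assume $|X\cap T|\ge|T|/2$.
Obtain $T'$ from $X\cap T$ by deleting one node, and fix a perfect matching $M_0$ of $T\setminus T'$.
Exactly one edge of $M_0$ lies in $\delta(X)$.
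For every perfect matching $M$ of $T'$, the set $M\cup M_0$ is thus a $T$-join whose inequality is tight at $v$.
It follows that $x(M\cup M_0)\ge\eps$ is valid for $Q$.
Moreover, $Q$ contains the characteristic vector of $\delta(U)$ for every odd $U\subseteq T'$.
The matrix of slacks is $S_{|T'|}(\eps)$, and $|T'|\ge|T|/2-1$, so we conclude as before.
\end{proof}

Theorem~\ref{ThmIntro} is case~(ii) with $T=V_n$.
Since $\eps$ is arbitrary, a compactness argument eliminates it altogether.

\begin{corollary}\label{CorDecide}
There is a constant $c>0$ such that the following holds for all large even $n$.
Suppose that $Q\subseteq\R^{E_n}$ has a semidefinite extension of size at most $2^{cn}$ and contains the characteristic vectors of all perfect matchings.
Then $Q$ contains a point $x\in[0,1]^{E_n}$ with $x(\delta(U))=0$ for some odd set $U$.
\end{corollary}
\begin{proof}
Add to the extension the constraints $0\le x\le1$ and a bound on the trace that is large enough to retain a preimage of each perfect matching.
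This increases the size by $O(n^2)$ and defines a compact set $Q'\subseteq Q$.
If the claim fails, then there is an $\eps\in(0,1]$ with $x(\delta(U))\ge\eps$ for all $x\in Q'$ and all odd $U$.
For small $c$, Proposition~\ref{PropFactor} then contradicts Theorem~\ref{ThmMatrix}.
\end{proof}

Thus, consider a semidefinite program of subexponential size that tests a graph by forcing the variables of its non-edges to zero.
If it is a relaxation of the perfect-matching polytope, then it accepts some disjoint union of two odd cliques.

Recall that a \emph{real monotone span program} is a list of real vectors, each labelled by an input variable, together with a target vector.
It accepts an input if the vectors whose variables equal $1$ span the target, and its size is the length of the list.

\begin{corollary}\label{CorMonotone}
For even $n$, every monotone circuit and every real monotone span program that decides whether a graph on $n$ nodes has a perfect matching has size $2^{\Omega(n)}$.
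\end{corollary}
\begin{proof}
Given a circuit with $s$ gates of fan-in two, introduce a variable $x_g\in[0,1]$ for every gate $g$, using the edge variables for the inputs.
Impose $x_g\le x_{g'}+x_{g''}$ if $g=g'\vee g''$, and $x_g\le x_{g'}$, $x_g\le x_{g''}$ if $g=g'\wedge g''$.
Set the output variable to $1$.

Given a span program with vectors $v_1,\dots,v_s$ and labels $e_1,\dots,e_s$, require instead that $x\in[0,1]^{E_n}$ and that $\sum_i\lambda_iv_i$ equals the target for some $\lambda$ with $|\lambda_i|\le Kx_{e_i}$.
Here $K$ is chosen large enough to make every perfect matching feasible.

In both cases we obtain a linear extension of size $O(s+n^2)$ of a polytope that contains all perfect matchings.
The support of each point of this polytope is an accepted graph.
For circuits this holds because, by induction, every gate that evaluates to $0$ on the support has $x_g=0$.
Since an accepted graph has an edge in every odd cut, Corollary~\ref{CorDecide} gives $s=2^{\Omega(n)}$.
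\end{proof}

All matchings in the proof of Proposition~\ref{PropReduction} lie in one graph of bounded degree.
For that graph, the lower bounds are therefore exponential in the number of edges.
The constants in our exponents are extremely small, and we have made no attempt to optimize them.

\begin{thebibliography}{99}
\small
\bibitem{Ando} T.~Ando. Comparison of norms $|||f(A)-f(B)|||$ and $|||f(|A-B|)|||$. \emph{Math. Z.} 197, 1988.
\bibitem{Bollobas} B.~Bollob\'as. The isoperimetric number of random regular graphs. \emph{European J. Combin.} 9, 1988.
\bibitem{BraunPokutta} G.~Braun and S.~Pokutta. The matching problem has no fully polynomial size linear programming relaxation schemes. \emph{IEEE Trans. Inform. Theory} 61, 2015.
\bibitem{Cavalar} B.~Cavalar, M.~G\"o\"os, A.~Riazanov, A.~Sofronova and D.~Sokolov. Monotone circuit complexity of matching. ECCC TR25-102, 2025.
\bibitem{Edmonds} J.~Edmonds. Maximum matching and a polyhedron with 0,1-vertices. \emph{J. Res. Nat. Bur. Standards} 69B, 1965.
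\bibitem{Forster} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65, 2002.
\bibitem{GPT} J.~Gouveia, P.~Parrilo and R.~Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.} 38, 2013.
\bibitem{Grigoriev} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.} 259, 2001.
\bibitem{Hrubes} P.~Hrube\v{s}. On $\epsilon$-sensitive monotone computations. \emph{Comput. Complexity} 29, 2020.
\bibitem{KothariLin} P.~K.~Kothari and A.~D.~Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300, 2026.
\bibitem{LRS} J.~R.~Lee, P.~Raghavendra and D.~Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{STOC}, 2015.
\bibitem{LiebRuskai} E.~H.~Lieb and M.~B.~Ruskai. Proof of the strong subadditivity of quantum-mechanical entropy. \emph{J. Math. Phys.} 14, 1973.
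\bibitem{OliveiraPudlak} M.~de Oliveira Oliveira and P.~Pudl\'ak. Representations of monotone Boolean functions by linear programs. \emph{CCC}, 2017.
\bibitem{OpenAI} OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, \texttt{github.com/openai/math}, October 2026.
\bibitem{PadbergRao} M.~W.~Padberg and M.~R.~Rao. Odd minimum cut-sets and $b$-matchings. \emph{Math. Oper. Res.} 7, 1982.
\bibitem{Part} F.~Part. Nonnegative rank bounds for the algebraic monotone calculus. arXiv:2611.01055, 2026.
\bibitem{PitassiRobere} T.~Pitassi and R.~Robere. Strongly exponential lower bounds for monotone computation. \emph{STOC}, 2017.
\bibitem{Razborov} A.~A.~Razborov. Lower bounds on monotone complexity of the logical permanent. \emph{Math. Notes} 37, 1985.
\bibitem{Rothvoss} T.~Rothvo\ss. The matching polytope has exponential extension complexity. \emph{J. ACM} 64, 2017.
\bibitem{Sherstov} A.~A.~Sherstov. The pattern matrix method. \emph{SIAM J. Comput.} 40, 2011.
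\bibitem{VenturaEisenbrand} P.~Ventura and F.~Eisenbrand. A compact linear program for testing optimality of perfect matchings. \emph{Oper. Res. Lett.} 31, 2003.
\bibitem{WalterWeltge} M.~Walter and S.~Weltge. Extended formulations for radial cones. arXiv:1805.10325, 2018.
\bibitem{Yannakakis} M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.} 43, 1991.
\end{thebibliography}

\appendix
\section{Sums of squares and parity constraints}\label{SecAppendix}

\begin{proof}[Proof of Proposition~\ref{PropGrigoriev}]
Let $d:=\gamma_0N=ht/12$, and call $X\subseteq W$ \emph{small} if $|X|\le t/6$.
Since $H$ is connected, distinct small sets have distinct cuts.
Define a linear functional $\ell$ by $\ell(\chi_S):=\prod_{u\in X}b_u$ if $S=\delta_H(X)$ for a small set $X$, and by $\ell(\chi_S):=0$ otherwise.
Then $\ell(1)=1$, and $\ell(f)=0$ because $f=\sum_u(1-b_u\chi_{\delta_H(u)})/2$.

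For edge sets of size at most $d$, write $S\sim S'$ if $S\triangle S'$ is the cut of a small set.
Suppose that $S\sim S'$ and $S'\sim S''$, witnessed by $X$ and $X'$.
The set $X\triangle X'$ has at most $t/3$ nodes, and its cut $S\triangle S''$ has at most $2d$ edges.
By expansion, $|X\triangle X'|\le2d/h=t/6$.
Hence $\sim$ is an equivalence relation, and $\ell(\chi_S\chi_{S''})=\ell(\chi_S\chi_{S'})\,\ell(\chi_{S'}\chi_{S''})$ within each class.

The matrix $(\ell(\chi_S\chi_{S'}))_{|S|,|S'|\le d}$ is therefore block diagonal, and each block has the form $ss\tp$ for a sign vector $s$.
So $\ell$ is nonnegative on sums of squares of degree $d$, whereas $\ell(f-\eps)=-\eps<0$.
\end{proof}

\end{document}
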